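\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Convex integration in codimension at most the dimension]
{The Monge-Amp\`ere system and isometric immersions: convex integration in codimension at most the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\C^{1,\alpha}$ solutions of the Monge-Amp\`ere system and of the isometric immersion system, in dimension $d$ and codimension $k\le d$, are dense among subsolutions whenever
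$\alpha<\frac{k+r}{2d-k+r}$, where $r=\min\{k,\lfloor\frac{d-k}{2}\rfloor\}$.
Up to rounding, this exponent depends only on $k/d$. It is $k/d$ for $k\le d/3$, passes $1/2$ at $k=3d/5$, and reaches $1$ at $k=d$. The exponents in the literature are of order $1/d$ throughout this range.

The proof uses corrugations whose second derivatives are concentrated on nested families of slabs in general position, and whose directions turn along the slabs.
\end{abstract}

\maketitle

\section{Introduction}

We study how much regularity convex integration can achieve with few normal directions. Three systems on a domain $\omega\subset\R^d$ are involved. The Monge-Amp\`ere system, introduced by Lewicka \cite{L}, reads:
\begin{equation*}\tag{MA}\label{MA}
v:\omega\to\R^k,\qquad
\big[\langle\partial_i\partial_sv,\partial_j\partial_tv\rangle-\langle\partial_i\partial_tv,\partial_j\partial_sv\rangle\big]_{i,j,s,t}=F .
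\end{equation*}
Its weak form is the Von K\'arm\'an system:
\begin{equation*}\tag{VK}\label{VK}
v:\omega\to\R^k,\quad w:\omega\to\R^d,\qquad \tfrac12(\nabla v)^T\nabla v+\sym\nabla w=A .
\end{equation*}
This is in turn the small slope approximation of the isometric immersion system:
\begin{equation*}\tag{II}\label{II}
u:\omega\to\R^{d+k},\qquad(\nabla u)^T\nabla u=g .
\end{equation*}
A system is \emph{flexible up to the exponent $\alpha_0$} if, for smooth data and each $\alpha<\alpha_0$, every strict subsolution is a uniform limit of $\C^{1,\alpha}$ solutions.

\medskip

\noindent Write $d_*=d(d+1)/2$. In codimension one, the $\C^1$ theorem of Nash and Kuiper \cite{Na,Ku} was extended to the exponent $\frac1{1+2d_*}$ by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}, to $\frac1{1+d^2-d}$ by Cao, Hirsch and Inauen \cite{CHI}, and to $\frac1{2d-1}$ by Inauen \cite{In}. The exponent $1$ was reached in high codimension by K\"all\'en \cite{Ka}. The required codimension was lowered to $d_*-d+1$ by Cao, Hirsch, Inauen and Lewicka \cite{CHIL}; see \cite{L2} for $d=2$. For general $k$, the available exponent is $\frac{1}{1+2d_*/k}$, proved for (\ref{VK}) in \cite{L} and for (\ref{II}) by Lewicka and Li \cite{LL}. For $k=d$ see also \cite{CS} and \cite{Z}, where $\frac1{d+1}$ is obtained. Complete tables are given in \cite{IL}.

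\medskip

\noindent Thus, for $d\ge3$ and $k\le d$, these exponents are at most $\frac1{d+1}$, and values above $\frac12$ require a codimension quadratic in $d$. Lewicka and Li \cite{LL} ask how to interpolate between \cite{In} and \cite{CHIL}, and whether more is possible. We give an exponent for every $k$ which improves both endpoints when $d\geq 3$.

\subsection{Flexibility in codimension $\mathbf{k\le d}$}
For $1\le k\le d$ we set:
\begin{equation}\label{alpha0}
r=\min\Big\{k,\Big\lfloor\frac{d-k}2\Big\rfloor\Big\},\qquad \alpha_0=\frac{k+r}{2d-k+r}\;\ge\;\frac{k}{2d-k}.
\end{equation}
Below, $\beta\in(0,2]$, and $\C^\beta$ means $\C^{0,\beta}$ if $\beta\le1$ and $\C^{1,\beta-1}$ otherwise.

\begin{theorem}\label{thVK}
Let $\omega\subset\R^d$ be a bounded domain. Let $v\in\C^1(\bar\omega,\R^k)$, $w\in\C^1(\bar\omega,\R^d)$ and $A\in\C^\beta(\bar\omega,\R^{d\times d}_\sym)$ satisfy $\frac12(\nabla v)^T\nabla v+\sym\nabla w<A$ on $\bar\omega$. Then, for every
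\begin{equation}\label{range}
0<\alpha<\min\{\beta/2,\alpha_0\},
\end{equation}
the pair $(v,w)$ is a uniform limit of solutions to (\ref{VK}) of class $\C^{1,\alpha}(\bar\omega)$.
\end{theorem}

\begin{theorem}\label{thII}
Let $\bar\omega\subset\R^d$ be diffeomorphic to a closed ball and let $g\in\C^\beta(\bar\omega)$ be a Riemannian metric. Let $u\in\C^1(\bar\omega,\R^{d+k})$ be an immersion with $(\nabla u)^T\nabla u<g$ on $\bar\omega$. Then, for every $\alpha$ in (\ref{range}), $u$ is a uniform limit of solutions to (\ref{II}) of class $\C^{1,\alpha}(\bar\omega)$.
\end{theorem}

\noindent For $k>d$ both theorems hold with $\alpha_0=1$, by using only $d$ of the normal directions. Some values of $\alpha_0$ are:
$$
\begin{array}{c|c|c|c|c}
k & k\le d/3 & k\ge d/3,\ d-k\text{ even} & k=d-1 & k=d\\ \hline
\alpha_0 & k/d & (d+k)/(5d-3k) & (d-1)/(d+1) & 1
\end{array}
$$
This improves the results quoted above for every $d\ge3$ and every $k\le d_*-d$. For $d=2$ it recovers them.

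\medskip

\noindent The range $k<d$ is the classical range of rigidity: a flat $d$-ball has no smooth isometric immersions into arbitrarily small balls of $\R^{2d-1}$, see \cite{VWKG}. By Theorem \ref{thII}, it has such immersions in $\C^{1,\alpha}$ for all $\alpha<\frac{d-1}{d+1}$. Hence $\frac12$, which has been proposed as a critical exponent for (\ref{II}) in \cite{Gr,DI}, is not the threshold of this rigidity when $d\ge4$.

We do not claim that $\alpha_0$ is optimal for $k<d$. In particular, we do not determine the critical exponent for surfaces in $\R^3$, and we do not treat closed manifolds.

\subsection{The ``stage'' and the ``round''}
Given a tuple $b=(b^a)$ of symmetric matrix fields, one for each component of $v$, we write:
$$\mathcal Q_b(v,w)=\tfrac12(\nabla v)^T\nabla v+\sym\nabla w-\langle v,b\rangle,\qquad\langle v,b\rangle=\sum_av^ab^a .$$
The field $b$ stands for the Hessian, or the second fundamental form, of the current subsolution. Including it to treat (\ref{VK}) and (\ref{II}) together is an idea of Inauen and Lewicka \cite{IL}.

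Fix constants $\{K_j\}_{j\ge0}$. A pair $(D,b)$ of smooth fields on $\R^d$, with $D$ symmetric, is \emph{tame} if $\|\nabla^jD\|_0+\|\nabla^jb\|_0\le K_j$ for all $j$. Both theorems follow by iterating:

\begin{theorem}\label{thstage}
Let $\gamma>\frac{d-k}{k+r}$. There are arbitrarily large $\sigma$, each with a constant $C_\sigma$ and a constant matrix $H\in\R^{d\times d}_\sym$, such that every tame pair $(D,b)$ admits smooth $v:\R^d\to\R^k$ and $w:\R^d\to\R^d$ with:
$$\|D+H-\mathcal Q_b(v,w)\|_0\le\frac1\sigma,\qquad\|\nabla^2v\|_0\le\sigma^\gamma,\qquad\|v\|_2+\|w\|_2\le C_\sigma .$$
\end{theorem}

\noindent A stage is made of ``rounds''. A round uses $p$ normal directions to reduce the deficit in $p$ of the variables, at almost no cost in the corresponding second derivatives. Write $x=(y,z)\in\R^p\times\R^{d-p}$. For $s\ge1$, a symmetric matrix field $\E$ and a function $f$, put:
\begin{gather*}
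\nabla_s=(s^{-1}\nabla_y,s^{-2}\nabla_z),\qquad
|\E|_s=s^2\|\E_{yy}\|_0+s\|\E_{yz}\|_0+\|\E_{zz}\|_0,\\
[f]_s=s^{-2}|\nabla^2f|_s .
\end{gather*}
The operator $\nabla_s$ acts on matrices entrywise. The quantity $|\E|_s$ is nondecreasing in $s$, while $[f]_s$ is nonincreasing in $s$ and comparable to $s^2\|\nabla_s^2f\|_0$.

\begin{theorem}\label{thround}
Let $\epsilon\in(0,1)$. There are integers $N,C_0$, depending only on $d,\epsilon$, with the following property. Let $1\le p\le d$ and $\Lambda=\mu^N$, where $\mu$ is a sufficiently large power of $2$. There is $H\in\R^{d\times d}_\sym$, depending only on $d,p,\epsilon,\mu$, with:
$$H_{zz}=0,\qquad H_{yy}\ge\Lambda^{-2}\Id_p,$$
such that every tame pair $(D,b)$ admits smooth $v:\R^d\to\R^p$, $w:\R^d\to\R^d$ satisfying, for all $j\ge0$:
\begin{gather*}
\big|\nabla_\Lambda^j\big(D+H-\mathcal Q_b(v,w)\big)\big|_\Lambda\le C\Lambda^\epsilon,\qquad
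|\nabla_\Lambda^j\nabla^2v|_\Lambda\le C\Lambda^{2+\epsilon},\\
\|\nabla_\Lambda^jv\|_0+\|\nabla_\Lambda^jw\|_0\le C\Lambda^{C_0}.
\end{gather*}
The threshold for $\mu$ depends only on $d,\epsilon$ and the tameness constants. The constants $C$ depend on these and on $j$.
\end{theorem}

\noindent Let us explain why $p$ directions suffice, although the deficit has $p(p+1)/2$ rank-one components in $y$. Up to a symmetric gradient and a small error, each component can be moved onto thin parallel slabs. At most $p$ slabs in general position meet at a point. The corresponding corrugations can therefore be kept mutually orthogonal, provided their directions turn along the slabs.

Turning creates an error. We postpone it by taking the wavelength $J$ scales finer than the spacing of the slabs, so that the loss is incurred only once every $J$ scales. To leave room for later corrugations, the second derivative of each profile is supported in a Cantor-type intersection of slabs of all later scales.

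Cycling through the variables with $p=k$ gives the exponent $\frac k{2d-k}$. The gain $r$ in (\ref{alpha0}) comes from corrugating $r$ resting coordinate functions as if they were additional normal directions.

\medskip

\noindent Several ingredients have precedents. Our integration by parts is that of \cite[Lemma 2.1]{L} and \cite{CHI}. Reusing a normal direction by exploiting the structure of earlier corrugations appears in \cite{CHIL,In}. Separating building blocks in space recalls the Mikado flows of \cite{DS}. The graded covers in Lemma \ref{larr} are standard in dimension theory \cite{Os}, and Lemma \ref{lerr}(ii) is a paraproduct estimate in the manner of \cite{Bo}.

\subsection{The Monge-Amp\`ere system}
Following \cite{L}, suppose that:
$$F_{ij,st}=\partial_i\partial_tA_{js}+\partial_j\partial_sA_{it}-\partial_i\partial_sA_{jt}-\partial_j\partial_tA_{is},$$
and call $v$ a weak solution of (\ref{MA}) if (\ref{VK}) holds for some $w$. Any smooth $v$, together with $w=-Cx$ for large $C$, is a strict subsolution. Theorem \ref{thVK} therefore yields:

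\begin{corollary}
If $A\in\C^\beta(\bar\omega)$ and $\alpha$ satisfies (\ref{range}), then the weak solutions of (\ref{MA}) of class $\C^{1,\alpha}(\bar\omega,\R^k)$ are dense in $\C^0(\bar\omega,\R^k)$.
\end{corollary}

\subsection{Organization of the paper and notation}
Section \ref{s2} constructs a single corrugation. Theorem \ref{thround} is proved in section \ref{s3}, Theorem \ref{thstage} in section \ref{s4}, and Theorems \ref{thVK} and \ref{thII} in section \ref{s5}.

We write $\|\cdot\|_j$ for the $\C^j$ norm and $\xi\odot\eta=\sym(\xi\otimes\eta)$. For vector fields, $dv\odot d\tilde v=\sum_a\nabla v^a\odot\nabla\tilde v^a$ and $dv^2=dv\odot dv$. Functions on $\bar\omega$ are restrictions of functions of the same class on $\R^d$. We use the commutator estimate \cite[Lemma 2.1]{CDS} for a mollifier $\phi$, together with its rescalings:
\begin{equation}\label{comm}
\|\nabla^j((f\tilde f)*\phi-(f*\phi)(\tilde f*\phi))\|_0\le C_j\|\nabla f\|_0\|\nabla\tilde f\|_0 .
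\end{equation}

\section{Convex integration: preparatory statements and the ``step''}\label{s2}

In this and the next section, $p$ and an integer $J>d^2$ are fixed, and $\mu$ is a large power of $2$. We set:
$$N=J^2,\qquad\Lambda_n=\mu^n,\qquad\Lambda=\Lambda_N .$$
Constants $c,C>0$ are independent of $\mu$, and $X\lesssim Y$ means $X\le C(\log\mu)^CY$.

Let $(\xi_n,\eta_n)\in\R^p\times\R^{d-p}$ run periodically through the $M\le d^2$ pairs:
$$(e_i,0),\qquad(e_i+e_{i'},0),\qquad(e_i,e_l),\qquad\text{where } i,i'\le p<l,\ \ i<i' .$$
Viewing $\xi_n,\eta_n$ as vectors in $\R^d$, the $n$-th step will cancel a multiple of:
$$\zeta_n=\xi_n\odot\xi_n+2\Lambda_n\,\xi_n\odot\eta_n .$$

\medskip

\noindent We first place the slabs. A family of sets or functions on $\R^p$ is \emph{periodic} if it consists of the $\Z^p$-translates of finitely many members.

\begin{lemma}\label{larr}
There is $\rho\in(0,1)$, and for each $n\le N$ there are:
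\begin{itemize}
\item families of hyperplanes $\Pi_{f,n}=\{\langle\xi_f,y\rangle\in t_{f,n}+\Z\}$, for $1\le f\le n$,
\item periodic smooth partitions of unity $\{\psi_P\}_{P\in\mathcal P_{f,n}}$ on $\R^p$ with compact supports, for $1\le f<n$,
\item a periodic cover $\{C_\tau\}_{\tau\in\mathcal T_n}$ of $\Pi_{n,n}$ by compact convex sets, with grades $i(\tau)\in\{0,\ldots,p-1\}$,
\end{itemize}
all independent of $\mu$, such that the $5\rho$-neighbourhoods $\hat C_\tau$ of $C_\tau$ satisfy:
\begin{itemize}
\item[(i)] distinct $\hat C_\tau$ of the same grade are disjoint,
\item[(ii)] there are at most $p-1-i(\tau)$ pairs $(f,P)$, with $f<n$ and $P\in\mathcal P_{f,n}$, for which $\hat C_\tau$ meets both $\Pi_{f,n}$ and $\operatorname{supp}\psi_P$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $n$. Tile $\R^p$ by the closed dual cells of a periodic triangulation. The points lying in at least $m$ tiles form a polyhedron of codimension at least $m-1$. Assign a translate of this tiling to each $f<n$. For generic translations and generic $t_{f,n}$, these polyhedra and the hyperplanes are in general position.

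Triangulate $\Pi_{n,n}$ periodically, so that its intersections with each $\Pi_{f,n}$ and each tile are subcomplexes. Let $\mathcal T_n$ be the set of simplices and $i(\tau)=\dim\tau$. If $\tau$ lies in $m_f$ tiles of the $f$-th tiling, general position gives:
\begin{equation}\label{count}
i(\tau)\le p-1-\sum_{f<n:\;\tau\subset\Pi_{f,n}}m_f .
\end{equation}

Define $C_\tau$ by increasing dimension. The part of $\tau$ not covered by the interiors of the sets of lower grade lies in a nonempty compact convex subset of the open simplex. Let $C_\tau$ be a small closed neighbourhood of that subset in $\R^p$. We can arrange that sets of the same grade are disjoint, and that $C_\tau$ meets a tile or a $\Pi_{f,n}$ only if that set contains $\tau$. By periodicity, this persists after a small uniform thickening. Taking each $\psi_P$ supported close to one tile, (ii) follows from (\ref{count}).
\end{proof}

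\noindent Put $I_{f,n}=t_{f,n}+(-\frac\rho2,\frac\rho2)+\Z$, and $I_{f,n}=\R$ if $n>N$. For $\tau\in\mathcal T_n$ define:
$$S_{f,n}=\{y:\Lambda_n\langle\xi_f,y\rangle\in I_{f,n}\},\qquad U^j_\tau=\{y:\operatorname{dist}(\Lambda_ny,C_\tau)<j\rho\}.$$
We identify these sets with their products with $\R^{d-p}$. The next lemma provides the directions of the corrugations.

\begin{lemma}\label{lnor}
For $n\le N$ there are unit vectors $\{E_\tau\in\R^p\}_{\tau\in\mathcal T_n}$ and a field $\nu_n(y)=\sum_{\tau\in\mathcal T_n}\varphi_\tau(y)E_\tau$ such that:
\begin{itemize}
\item[(i)] for each $y$, the vectors $\{E_\tau:\tau\in\mathcal T_n,\ y\in U_\tau^4\}$ have Gram determinant at least $c$,
\item[(ii)] $\operatorname{supp}\varphi_\tau\subset U^2_\tau$, $\|\varphi_\tau\|_0\le1$, $\|\nabla^j\varphi_\tau\|_0\lesssim\Lambda_n\Lambda_{n+J}^{j-1}$ for $j\ge1$, and $|\nu_n|\ge c$ on $S_{n,n}$,
\item[(iii)] for $f<n$ and $\tau\in\mathcal T_n$, we have on $U^4_\tau\cap S_{f,n}$:
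$$\langle E_\tau,\nu_f\rangle=0\ \text{ if }n<f+J,\qquad|\langle E_\tau,\nu_f\rangle|\lesssim\Lambda_f/\Lambda_n\ \text{ if }n\ge f+J .$$
\end{itemize}
\end{lemma}

\begin{proof}
{\bf 1. (From vectors to fields)} Suppose that $\{E_\tau\}_{\tau\in\mathcal T_f}$ satisfy (i). Set $\nu_f^f=\sum\varphi^0_\tau E_\tau$, where $\varphi^0_\tau$ is a standard cut-off equal to $1$ on $U_\tau^{1/2}$ and supported in $U^1_\tau$. Then $|\nu^f_f|\ge c$ on $S_{f,f}$. Fix points $y_P\in\operatorname{supp}\psi_P$ and define:
$$\nu_f^m(y)=\sum_{P\in\mathcal P_{f,m}}\psi_P(\Lambda_my)\,\nu_f^{m-1}(y_P/\Lambda_m)\qquad\text{for }f<m\le\min\{f+J-1,N\}.$$
Let $\nu_f$ be the last of these fields.

The $m$-th operation is linear. It multiplies Lipschitz constants by at most $C$, and each further derivative costs $C\Lambda_m$. Moreover, the new value at $y$ is a convex combination of old values within distance $C/\Lambda_m$ of $y$. This gives (ii) for large $\mu$.

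\smallskip

{\bf 2. (Choice of vectors)} Assume that all $\nu_f$ with $f<n$ are defined, and let $\tau\in\mathcal T_n$. If $\hat C_\tau$ misses $\Pi_{f,n}$, then $U^4_\tau\cap S_{f,n}=\emptyset$. For each of the remaining $f$ we list:
\begin{itemize}
\item if $n<f+J$, the vectors $\nu_f^{n-1}(y_P/\Lambda_n)$ with $P\in\mathcal P_{f,n}$ and $\operatorname{supp}\psi_P\cap\hat C_\tau\ne\emptyset$,
\item if $n\ge f+J$, the value of $\nu_f$ at one point of $U^1_\tau$.
\end{itemize}
Let $V_\tau\subset\R^p$ be the orthogonal complement of all listed vectors. By Lemma \ref{larr}(ii), $\dim V_\tau\ge i(\tau)+1$. Every unit $E_\tau\in V_\tau$ satisfies (iii). Indeed, in the first case $E_\tau$ is orthogonal to $\nu^n_f$ on $U^5_\tau$, hence to $\nu_f$ on $U^4_\tau$. The second case follows from $\|\nabla\nu_f\|_0\lesssim\Lambda_f$.

We choose $E_\tau$ by increasing grade. Consider the collections of $\tau'\in\mathcal T_n$ with distinct grades below $i(\tau)$ and with $\hat C_{\tau'}\cap\hat C_\tau\neq\emptyset$. There are at most $C$ such collections, each with at most $i(\tau)$ members. For each one, pick a unit $e\in V_\tau$ orthogonal to its vectors $E_{\tau'}$. Boundedly many thin bands cannot cover the unit sphere of $V_\tau$, so some unit $E_\tau\in V_\tau$ has $|\langle E_\tau,e\rangle|\ge c$ for all these $e$. With Lemma \ref{larr}(i), this proves (i).
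\end{proof}

\noindent The following complex profiles replace the usual trigonometric ones.

\begin{lemma}\label{lpro}
Let $f\le N$ and $\lambda=\Lambda_{f+J}$. There are a smooth $\Gamma=\Gamma_f:\R\to\mathbb C$ of period $1/\Lambda_f$ and a number $\kappa_f\in[c,C]$ such that:
\begin{itemize}
\item[(i)] $\|\Gamma^{(j)}\|_0\lesssim\lambda^{j-1}$ for $j\le2$, and $B_f=|\Gamma'|^2$ has mean $1$,
\item[(ii)] the set $\{t:\Lambda_nt\in I_{f,n}\}$ contains $\operatorname{supp}\Gamma$ if $f\le n<f+J$, and it contains $\operatorname{supp}\Gamma''$ for all $n\ge f$,
\item[(iii)] $(\Gamma')^2=P''$ and $\bar\Gamma'\Gamma=Q'-i\kappa_fB_f/\lambda$, where $\|P^{(j)}\|_0+\|Q^{(j)}\|_0\lesssim\lambda^{j-2}$ for $j\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a small fixed $\ell_0>0$ and $\ell\in\mu^{-1}\Z\cap[\ell_0,2\ell_0]$. Let $\chi_0\ge0$ be a bump supported in an interval of length $\ell_0/8$ around a fixed point of $I_{f,f+J}\cap(0,1)$. Let $\chi_n\ge0$ be nonzero, smooth, $1$-periodic and supported in $I_{f,n}$. Define the probability density:
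$$\chi(s)=c_\mu\,\chi_0(s)\prod_{f+J<n\le N}\chi_n(\mu^{n-f-J}s).$$
By averaging, $c_\mu$ stays bounded as $\mu\to\infty$. With $\Delta(s)=(\ell-|s|)_+$ and $(\epsilon_0,\ldots,\epsilon_3)=(1,i,i,1)$, put:
$$\gamma_0=\chi*\Delta,\qquad\gamma_1=\gamma_0+i\gamma_0(\cdot-\ell),\qquad\gamma=\sum_{j=0}^3\epsilon_j\gamma_1(\cdot-4j\ell).$$
The four summands have disjoint supports in $I_{f,f+J}\cap(0,1)$. The function $\gamma''$ is a combination of translates of $\chi$ by multiples of $1/\mu$. It is thus bounded, and $\mu^{n-f-J}s\in I_{f,n}$ on its support for all $n\ge f+J$.

Since $\sum\epsilon_j^2=\sum j\epsilon_j^2=0$, we have $\int(\gamma')^2=\int s(\gamma')^2=0$. Further, $\int\Delta(s+u)\Delta'(s-\ell)\,ds\ge\ell^2/4$ for $|u|\le\ell/8$, so that:
$$\operatorname{Im}\int\bar\gamma\gamma'=8\int\gamma_0\,\gamma_0'(\cdot-\ell)\ge2\ell^2 .$$
Set $\kappa_f=\operatorname{Im}\int\bar\gamma\gamma'/\int|\gamma'|^2$. Then $(\gamma')^2$ has a second primitive, and $\bar\gamma'\gamma+i\kappa_f|\gamma'|^2$ has a primitive, both supported in $(0,1)$ and bounded in $\C^2$.

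Let $\mathcal J$ be the set of integers $j$ with $\Lambda_n[j,j+1]/\lambda\subset I_{f,n}$ for $f\le n<f+J$. It has period $\mu^J$. Its density is at least $c$, because it suffices to restrict each of the last $J$ base-$\mu$ digits of $j$ to a set of $c\mu$ values. The function $\Gamma(t)=c'_\mu\lambda^{-1}\sum_{j\in\mathcal J}\gamma(\lambda t-j)$, normalized as in (i), has all the stated properties.
\end{proof}

\medskip

\noindent We now describe the errors. Write $\E\equiv\E'$ if $\E-\E'=\sym\nabla w$ for a smooth $w$ with $\|w\|_0\lesssim\Lambda^{C_0}$, where $C_0=C_0(d,J)$. In all our applications, the fields involved and their gradients are bounded by fixed powers of $\Lambda$. We take this as a standing assumption, and the bound on $w$ is then automatic.

For functions $f,g$, a vector field $Z$, and profiles $P,Q$ evaluated at $t=\langle\xi,y\rangle$, the product rule gives:
\begin{equation}\label{ibp}
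\nabla f\odot\nabla g\equiv-g\nabla^2f,\qquad Q'\xi\odot Z\equiv-Q\,\sym\nabla Z,\qquad fP''\xi\odot\xi\equiv P\nabla^2f .
\end{equation}
We say that $\E\in\A_m(K)$ if:
$$\E\equiv\sum_s\E_s+\E',\qquad|\nabla_s^j\E_s|_s\lesssim K\ \text{ for all }j\geq 0,\qquad|\E'|_\Lambda\lesssim K .$$
Here $s$ runs over the powers of $2$ in $[\Lambda_m,\Lambda)$, so there are $\lesssim1$ terms, and none if $m\ge N$.

Fix an even mollifier $\phi$ supported in the ball of radius $\rho/2$. Let $f_{(s)}$ be the convolution of $f$ with the normalized kernel proportional to $\phi(sy,s^2z)$. Taylor's formula gives, for all $j$:
\begin{equation}\label{moll}
\|f-f_{(s)}\|_0+\|\nabla_s^j(f_{(2s)}-f_{(s)})\|_0\lesssim\min_{0\le i\le2}\|\nabla_s^if\|_0 .
\end{equation}

\begin{lemma}\label{lerr}
Let $\lambda=\Lambda_m$.
\begin{itemize}
\item[(i)] If $|\E|_\lambda+\lambda^2\|\nabla_\lambda^2\E_{yy}\|_0+\lambda\|\nabla_\lambda\E_{yz}\|_0\lesssim K$, then $\E\in\A_m(K)$.
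\item[(ii)] Let $\lambda^2\|g\|_0+[g]_\lambda\lesssim K_1$. Assume $[f]_\lambda\lesssim K_2$ on the $(\rho/\lambda)$-neighbourhood of $\operatorname{supp}g$. Then $\nabla f\odot\nabla g\in\A_m(K_1K_2)$. The same holds for sums of such terms whose neighbourhoods have bounded overlap.
\end{itemize}
\end{lemma}

\begin{proof}
If $m\ge N$, use $|\cdot|_\Lambda\le|\cdot|_\lambda$ and (\ref{ibp}). Let $m<N$. For (i), write:
$$\E=\E_{(\lambda)}+\sum_s(\E_{(2s)}-\E_{(s)})+(\E-\E_{(\Lambda)}).$$
Apply (\ref{moll}) with $i=2,1,0$ to the $yy$, $yz$, $zz$ blocks, and use $\|\nabla_s^i\cdot\|_0\le(\lambda/s)^i\|\nabla_\lambda^i\cdot\|_0$.

For (ii), telescope $\nabla f_{(s)}\odot\nabla g_{(s)}$ and use (\ref{ibp}):
\begin{align*}
-\nabla f\odot\nabla g\equiv{}&g_{(\lambda)}\nabla^2f_{(\lambda)}+\sum_s\Big((f_{(2s)}-f_{(s)})\nabla^2g_{(2s)}+(g_{(2s)}-g_{(s)})\nabla^2f_{(s)}\Big)\\
&+(f-f_{(\Lambda)})\nabla^2g+(g-g_{(\Lambda)})\nabla^2f_{(\Lambda)} .
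\end{align*}
Each term obeys the required bound by (\ref{moll}) and the monotonicity of $[\cdot]_s$. All terms are supported in the stated neighbourhood and involve $f$ only there.
\end{proof}

\noindent The next lemma is the ``step''. The profiles $\Gamma_n,B_n$ are always evaluated at $\langle\xi_n,y\rangle$.

\begin{lemma}\label{lstep}
Let $n\le N$ and $\lambda=\Lambda_{n+J}$. Let $a$ be a real function with $\|\nabla_{\Lambda_n}^ja\|_0\lesssim h/\Lambda_n$ for all $j$. Define:
$$q=a\exp\big(i\lambda\Lambda_n\langle\eta_n,z\rangle/\kappa_n\big),\qquad G=2\operatorname{Re}(q\Gamma_n)\frac{\nu_n}{|\nu_n|},$$
with $G=0$ outside $S_{n,n}$. Then:
\begin{itemize}
\item[(i)] $\frac12dG^2-a^2B_n\zeta_n\in\A_{n+J}(h^2)$.
\item[(ii)] $\|G\|_1\lesssim h$, and $G=\sum_{\tau\in\mathcal T_n}G_\tau E_\tau$ with $\operatorname{supp}G_\tau\subset U^2_\tau$ and $\|\nabla_\lambda^jG_\tau\|_0\lesssim\mu^Jh\lambda^{-2}$ for $j\le2$.
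\item[(iii)] Let $n<m\le N$ and $\tau\in\mathcal T_m$. On $U^4_\tau$ we have $\langle E_\tau,G\rangle=0$ if $m<n+J$, and $[\langle E_\tau,G\rangle]_{\Lambda_m}\lesssim h$ if $m\ge n+J$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $n$ from $\Gamma,B,\xi$, and put $\hat\nu=\nu_n/|\nu_n|$. On $S_{n,n}$ there holds:
\begin{equation}\label{qb}
|\nabla_\lambda^jq|\lesssim\frac h{\Lambda_n}\mu^{-Jj}\quad(j\ge0),\qquad|\nabla_\lambda^j\hat\nu|\lesssim\mu^{-J}\quad(j\ge1).
\end{equation}
Together with Lemmas \ref{lnor}(ii) and \ref{lpro}(i), this gives (ii).

Let $G_0=2\operatorname{Re}(q\Gamma)$. Since $|\hat\nu|=1$, we have $dG^2=dG_0^2+G_0^2\,d\hat\nu^2$. Expanding the first term:
\begin{align*}
\tfrac12dG_0^2=a^2B\,\xi\odot\xi+\operatorname{Re}\Big(&2\bar\Gamma'\Gamma\,\xi\odot\bar q\nabla q+q^2(\Gamma')^2\xi\odot\xi+(\Gamma^2)'\xi\odot q\nabla q\\
&+|\Gamma|^2\nabla q\odot\nabla\bar q+\Gamma^2\nabla q\odot\nabla q\Big).
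\end{align*}
Observe that $\operatorname{Im}(\bar q\nabla q)=a^2\lambda\Lambda_n\eta_n/\kappa_n$. Hence, by Lemma \ref{lpro}(iii) and (\ref{ibp}):
\begin{align*}
\tfrac12dG^2-a^2B\zeta_n\equiv\tfrac12G_0^2\,d\hat\nu^2+\operatorname{Re}\Big(&P\nabla^2(q^2)-2Q\,\sym\nabla(\bar q\nabla q)-\Gamma^2\sym\nabla(q\nabla q)\\
&+|\Gamma|^2\nabla q\odot\nabla\bar q+\Gamma^2\nabla q\odot\nabla q\Big).
\end{align*}
The profiles $P,Q,\Gamma^2,|\Gamma|^2$ and their first two $\nabla_\lambda$-derivatives are $\lesssim\lambda^{-2}$. By (\ref{qb}), the matrices multiplying them, and all their $\nabla_\lambda$-derivatives, satisfy:
$$|\cdot|_\lambda\lesssim\lambda^4(h/\Lambda_n)^2\mu^{-2J}=\lambda^2h^2 .$$
Thus (i) follows from Lemma \ref{lerr}(i).

The first claim in (iii) follows from Lemmas \ref{lpro}(ii) and \ref{lnor}(iii). For the second, expand the Hessian of $2\operatorname{Re}(\Gamma q)\langle E_\tau,\hat\nu\rangle$. The terms in which $q$ or $\hat\nu$ is differentiated contribute $\lesssim\lambda(h/\Lambda_n)\mu^{-J}=h$ to $[\cdot]_\lambda$, and hence to $[\cdot]_{\Lambda_m}$. The remaining term is $2\operatorname{Re}(\Gamma''q)\langle E_\tau,\hat\nu\rangle\,\xi\odot\xi$. It is supported in $S_{n,m}$, so on $U^4_\tau$ it is $\lesssim\lambda(h/\Lambda_n)(\Lambda_n/\Lambda_m)\le h$.
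\end{proof}

\noindent Finally, every error can be distributed among the later steps. It is essential that the factor $\mu^{2M}$ below is lost only once.

\begin{lemma}\label{ldec}
If $\E\in\A_m(K)$, then $\E\equiv\sum_{m<n\le N}e_nB_n\zeta_n+\E'$, where:
$$\|\nabla^j_{\Lambda_n}e_n\|_0\lesssim\mu^{2M}K\Lambda_n^{-2}\quad\text{for all }j,\qquad|\E'|_\Lambda\lesssim\mu^{2M}K .$$
\end{lemma}

\begin{proof}
We use downward induction on $m$. If $m>N-M$, then $|\E_s|_\Lambda\le\mu^{2M}|\E_s|_s$ and we take $e_n=0$.

Let $m\le N-M$. It suffices to treat one term $\E_s$ with $\Lambda_m\le s<\Lambda_{m+1}$. Matching first its $yz$ block and then its $yy$ block, we write $\E_s$ as the sum of its $zz$ block and $\sum_{n=m+1}^{m+M}e_n\zeta_n$, where:
$$\|\nabla_s^je_n\|_0\lesssim Ks^{-2},\qquad\text{and}\qquad\|\nabla_s^je_n\|_0\lesssim K(s\Lambda_n)^{-1}\ \text{ if }\eta_n\ne0 .$$
The $zz$ block goes into $\E'$. Since $s\le\Lambda_n\le\mu^Ms$, the coefficients $e_n$ obey the claimed bound.

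By Lemma \ref{lpro}(i), $B_n=1+P_n''$ with $\|P_n^{(j)}\|_0\lesssim\Lambda_n^{j-2}$ for $j\le2$. So (\ref{ibp}) gives:
\begin{equation}\label{conc}
e_n(B_n-1)\zeta_n\equiv P_n\nabla^2e_n-2\Lambda_nP_n'\,\nabla e_n\odot\eta_n .
\end{equation}
The first term on the right has $|\nabla^j_{\Lambda_n}\cdot|_{\Lambda_n}\lesssim K$ for $j\le2$. The second has the same bound for $j\le1$, and it has no $yy$ block. By Lemma \ref{lerr}(i), both lie in $\A_n(K)\subset\A_{m+1}(K)$, where the induction hypothesis applies.
\end{proof}

\section{The ``round'': a proof of Theorem \ref{thround}}\label{s3}

{\bf 1. (Setting up the induction)} Define:
$$h_n=\mu^{J+(M+1)\lceil n/J\rceil}\quad(n>-J),\qquad A_n=h_n^2\Lambda_n^{-2},\qquad H=\sum_{n=1}^NA_n\zeta_n .$$
Then $H_{zz}=0$ and $H_{yy}\ge\Lambda^{-2}\Id_p$. Starting from $v_0=0$, we construct $v_n=v_{n-1}+R_n+G_n$. Here $G_n$ is a corrugation from Lemma \ref{lstep} with $h=h_n$, and $R_n$ is a correction with:
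\begin{equation}\label{Rb}
\|\nabla^j_{\Lambda_n}R_n\|_0\lesssim h_{n-J}\Lambda_n^{-2}\qquad\text{for }j\le2 .
\end{equation}
We maintain the following statement, in which $e_m$ and $\E'$ change with $n$:
\begin{equation}\label{ind}
\begin{gathered}
D+\sum_{f\le n}A_f\zeta_f+\langle v_n,b\rangle-\tfrac12dv_n^2\equiv\sum_{n<m\le N}e_mB_m\zeta_m+\E',\\
\|\nabla^j_{\Lambda_m}e_m\|_0\lesssim\mu^{2M}h_{m-J}^2\Lambda_m^{-2}=\mu^{-2}A_m,\qquad|\E'|_\Lambda\lesssim\mu^{2M}h_N^2 .
\end{gathered}
\end{equation}
For $n=0$ this is Lemma \ref{ldec}, because $D\in\A_0(1)$. Assume that the construction has been carried out up to $n-1$.

\medskip

{\bf 2. (Flattening the earlier corrugations)} For $\tau\in\mathcal T_n$ let $F_\tau=\langle E_\tau,v_{n-1}\rangle$. By Lemma \ref{lstep}(iii) and (\ref{Rb}):
\begin{equation}\label{Fb}
[F_\tau]_{\Lambda_n}\lesssim h_{n-J}\qquad\text{on }U^4_\tau .
\end{equation}
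Pick $y_\tau\in C_\tau/\Lambda_n$. Let $L_\tau(\cdot,z)$ be the affine function of $y$ that agrees with $F_\tau(\cdot,z)$ at $y_\tau$ and at its $p$ translates by $\rho/\Lambda_n$ along the coordinate axes. The base of $U^4_\tau$ is convex with diameter $\lesssim1/\Lambda_n$, so (\ref{Fb}) yields on $U^4_\tau$:
\begin{equation}\label{Lb}
|\nabla^j_{\Lambda_n}(F_\tau-L_\tau)|\lesssim h_{n-J}\Lambda_n^{-2}\quad(j\le2),\qquad[L_\tau]_{\Lambda_{n+J}}\lesssim\mu^{-J}h_{n-J}.
\end{equation}
The gain $\mu^{-J}$ comes from $\nabla_y^2L_\tau=0$.

Take a periodic smooth partition of unity on $\R^p$ with supports of diameter less than $\rho$, and rescale it by $\Lambda_n$ to obtain $\{\theta\}$. Let $\Sigma_\theta$ be the set of $\tau\in\mathcal T_n$ for which $U^2_\tau$ meets $\operatorname{supp}\theta$. For such $\tau$ we have $\operatorname{supp}\theta\subset U^3_\tau$. By Lemma \ref{lnor}(i), the vectors $\{E_\tau\}_{\tau\in\Sigma_\theta}$ have a dual basis $\{E^*_{\theta,\tau}\}$ in their span, with bounded coefficients. Define:
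$$R_n=-\sum_\theta\theta\sum_{\tau\in\Sigma_\theta}(F_\tau-L_\tau)E^*_{\theta,\tau}.$$
Then $R_n=\sum_\tau R_\tau E_\tau$, where each $R_\tau$ is supported in $U^3_\tau$ and obeys the bound in (\ref{Rb}). Moreover:
\begin{equation}\label{flat}
\langle E_\tau,v_{n-1}+R_n\rangle=L_\tau\qquad\text{on }U^2_\tau .
\end{equation}
Since $dv_{n-1}\odot dR_n=\sum_\tau\nabla F_\tau\odot\nabla R_\tau$, Lemma \ref{lerr} and (\ref{Fb}) give:
\begin{equation}\label{e1}
dv_{n-1}\odot dR_n+\tfrac12dR_n^2-\langle R_n,b\rangle\in\A_n(h_{n-J}^2).
\end{equation}

\medskip

{\bf 3. (Adding the corrugation)} Let $e_n$ be the coefficient in (\ref{ind}) at $n-1$. For large $\mu$ we have $|e_n|\le A_n/2$. Hence $a=(A_n+e_n)^{1/2}$ satisfies the assumption of Lemma \ref{lstep} with $h=h_n$. Let $G_n=\sum G_\tau E_\tau$ be the resulting field. By (\ref{flat}), (\ref{Lb}) and Lemmas \ref{lstep}(ii), \ref{lerr}(ii):
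$$d(v_{n-1}+R_n)\odot dG_n=\sum_\tau\nabla L_\tau\odot\nabla G_\tau\in\A_{n+J}(h_{n-J}h_n).$$
Lemma \ref{lerr}(i) gives $\langle G_n,b\rangle\in\A_{n+J}(\mu^Jh_n)$, and $\mu^J\le h_n$. Also $A_nB_n\zeta_n\equiv A_n\zeta_n$, by (\ref{conc}) with a constant coefficient. With Lemma \ref{lstep}(i), we obtain:
\begin{equation}\label{e2}
d(v_{n-1}+R_n)\odot dG_n+\tfrac12dG_n^2-\langle G_n,b\rangle-A_n\zeta_n-e_nB_n\zeta_n\in\A_{n+J}(h_n^2).
\end{equation}

Apply Lemma \ref{ldec} to (\ref{e1}) and (\ref{e2}). The first error contributes only to $e_m$ with $m>n$, where $h_{n-J}\le h_{m-J}$. The second contributes only to $e_m$ with $m>n+J$, where $h_n\le h_{m-J}$. This proves (\ref{ind}) at $n$.

\medskip

{\bf 4. (End of proof)} At $n=N$ we obtain $w_N$ with $\|w_N\|_0\lesssim\Lambda^{C_0}$ and $D+H-\mathcal Q_b(v_N,w_N)=\E'$. Put $K=\mu^{3J}h_N$. By (\ref{ind}), (\ref{Rb}) and Lemma \ref{lstep}(ii):
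$$|\E'|_\Lambda\lesssim K^2,\qquad\|v_N\|_1+[v_N]_\Lambda\lesssim K .$$
For the corrugations with $n+J>N$ we used $[\cdot]_\Lambda\le\mu^{2J}[\cdot]_{\Lambda_{n+J}}$.

Set $v=(v_N)_{(\Lambda)}$ and $w=(w_N)_{(\Lambda)}$. Then:
\begin{align*}
D+H-\mathcal Q_b(v,w)={}&\E'_{(\Lambda)}+(D-D_{(\Lambda)})+\big(\langle v,b\rangle-\langle v_N,b\rangle_{(\Lambda)}\big)\\
&+\tfrac12\big((dv_N^2)_{(\Lambda)}-dv^2\big).
\end{align*}
Each term has $|\nabla_\Lambda^j\cdot|_\Lambda\lesssim K^2$. For the two middle terms, (\ref{moll}) and (\ref{comm}) bound all entries and their $\nabla_\Lambda$-derivatives by $\lesssim K\Lambda^{-2}$. For the last term, use (\ref{comm}) with $\|\nabla_\Lambda\nabla_yv_N\|_0\lesssim K/\Lambda$ and $\|\nabla_\Lambda\nabla_zv_N\|_0\lesssim K$.

Finally, $K=\Lambda^{(M+5)/J}$. Choosing $J>2(d^2+5)/\epsilon$ gives all the asserted bounds and absorbs the logarithms. \qed

\section{The ``stage'': a proof of Theorem \ref{thstage}}\label{s4}

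{\bf 1. (The schedule)} Fix a small $\epsilon>0$. Take $C_0$ and a large $\Lambda$ as in Theorem \ref{thround}, and put $\vartheta=\Lambda^{C_0+5}$. Let:
$$T_1=m(d-r)(d-k),\qquad T_2=m(d-r)(k+r),\qquad T=T_1+T_2,$$
where the integer $m$ is so large that $\vartheta\le\Lambda^{\epsilon T}$. Constants below may depend on $T$ but not on $\Lambda$. A double prime refers to the last $r$ components; if $r=0$, all such objects are omitted.

We perform rounds $i=0,\ldots,T-1$, with sets $Y_i$ of active indices playing the role of the $y$ variables:
\begin{itemize}
\item for $i<T_1$, $Y_i$ consists of $i+1,\ldots,i+k+r$, reduced modulo $d-r$ to $\{1,\ldots,d-r\}$,
\item for $i\ge T_1$, $Y_i$ consists of $i+1,\ldots,i+k-r$, reduced in the same way, together with the last $r$ indices.
\end{itemize}
This is possible because $r\le k$ and $k+r\le d-r$. Each of the $d$ indices is active exactly $T_2$ times.

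Let $H_i$ be the matrix of Theorem \ref{thround} for $Y_i$. Its lower right $r\times r$ block $H_i''$ vanishes for $i<T_1$, and it is at least $\Lambda^{-2}\Id_r$ for $i\geq T_1$. Define the amplitudes:
$$h_i=\Lambda^{(\epsilon-2)i}\quad(i<T_1),\qquad h_i=\vartheta\Lambda^{(\epsilon-2)i}\quad(i\ge T_1),$$
and define a positive definite $r\times r$ matrix $S$ by:
\begin{equation}\label{S}
\tfrac12S^2=\sum_{i=T_1}^{T-1}h_i^2\Lambda^{2(i+T_1)}H_i'' .
\end{equation}
The first summand shows that $|S^{-1}|\le\vartheta^{-1}\Lambda^{1-\epsilon T_1}$.

\medskip

{\bf 2. (Induction hypothesis)} We construct $v_i$, $w_i$ and auxiliary maps $\Psi_i:\R^d\to\R^r$, starting from $v_0=0$, $w_0=0$, $\Psi_0=Sx''$. The map $\Psi_i$ supplies $r$ extra codimensions, and it is not changed after $i=T_1$. Round $i$ takes place in the coordinates $X^i$ given by:
$$X^i_a=\Lambda^{2i-\#\{j<i:\,a\in Y_j\}}x_a\quad(a\le d-r),\qquad(X^i)''=\Lambda^{i+\min\{i,T_1\}}S^{-1}\Psi_i .$$
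Put $\mathcal H_i=h_i^2\sum_{a,a'}(H_i)_{aa'}\nabla X^i_a\odot\nabla X^i_{a'}$ and:
$$\mathcal D_i=D+\sum_{j<i}\mathcal H_j-\mathcal Q_b(v_i,w_i)-\tfrac12d\Psi_i^2+\tfrac12d\Psi_0^2 .$$

Given a diffeomorphism $X$ of $\R^d$, any symmetric matrix field can be written as $\sum(\hat\E_{aa'}\circ X)\nabla X_a\odot\nabla X_{a'}$. We call the field \emph{tame in $X$} if $\hat\E$ and all its derivatives are bounded independently of $\Lambda$ and of $(D,b)$. We claim that $X^i$ is a diffeomorphism and that the following fields are tame in $X^i$:
\begin{equation}\label{tame}
h_i^{-2}\mathcal D_i,\qquad h_i^{-1}(b+\nabla^2v_i),\qquad\vartheta\Lambda^{-1}\nabla^2X^i,\qquad\Lambda^{(2-\epsilon)i}\nabla^2\Psi_i\ \ (\text{if }i\le T_1).
\end{equation}
This is clear for $i=0$. For $i\le T_1$, the third claim follows from the fourth and the bound on $S^{-1}$.

\medskip

{\bf 3. (Induction step)} Write $X=X^i$ and $h=h_i$. In the coordinates $X$, apply Theorem \ref{thround} to the deficit $h^{-2}\mathcal D_i$ and the tuple $h^{-1}(b+\nabla^2v_i)$. If $i<T_1$, append $h^{-1}\nabla^2\Psi_i$ to this tuple. The number of components is $|Y_i|$ in both cases.

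We obtain fields $V$, $W$ and an error $\E$. If $i\ge T_1$, extend $V$ by $V''=0$. With $V,W$ evaluated at $X$, set:
\begin{align*}
(v_{i+1},\Psi_{i+1})&=(v_i,\Psi_i)+hV,\\
w_{i+1}&=w_i-h\big(\nabla(v_i,\Psi_i)\big)^TV+h^2\sum_aW_a\nabla X_a .
\end{align*}
Denoting the pull-back by $X^*$, the product rule gives:
$$\mathcal D_{i+1}=h^2\Big(X^*\E-\sum_aW_a\nabla^2X_a\Big),\qquad\nabla^2(V\circ X)=X^*\nabla^2V+\sum_a\partial_aV\,\nabla^2X_a .$$

Let $L$ be the diagonal matrix with entries $\Lambda$ on $Y_i$ and $\Lambda^2$ elsewhere. By Theorem \ref{thround}, the fields $\Lambda^{4-\epsilon}X^*\E$ and $\Lambda^{2-\epsilon}X^*\nabla^2V$ are tame in $LX$. If a field is tame in $X$, then $\Lambda^2$ times that field is tame in $LX$. By the choice of $\vartheta$, both sums containing $\nabla^2X_a$ are therefore tame in $LX$ after multiplication by $\Lambda^4$. Since $h_{i+1}\ge\Lambda^{\epsilon-2}h$, the first, second and fourth claims in (\ref{tame}) hold at $i+1$ in the coordinates $LX$.

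If $i\ge T_1$, then $X^{i+1}=LX$, and the third claim is inherited because $|L|\le\Lambda^2$. If $i<T_1$, then:
$$X^{i+1}=(id+\Xi)\circ LX,\qquad\Xi=\big(0,\;\Lambda^{2+\epsilon i}S^{-1}V''\circ L^{-1}\big).$$
All derivatives of $\Xi$ are $O(\Lambda^{-2})$. So $id+\Xi$ is a diffeomorphism that preserves tameness, and the induction is complete.

\medskip

{\bf 4. (Removing the auxiliary map)} By (\ref{S}), the terms of $\sum_{i<T}\mathcal H_i$ with both indices $a,a'>d-r$ add up exactly to $\frac12d\Psi_T^2$. In every other term, one of $X^i_a$, $X^i_{a'}$ is linear and the other is linear plus bounded. Such a term is a constant matrix plus the symmetric gradient of a bounded field.

Consequently, $\mathcal D_T=D+H-\mathcal Q_b(v,w)$, where $v=v_T$ and $w$ is a modification of $w_T$. The constant matrix $H$ is independent of $(D,b)$, and $\|v\|_2+\|w\|_2$ is bounded in terms of $\Lambda$.

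\medskip

{\bf 5. (End of proof)} We have $\|\nabla X^T\|_0\le C\Lambda^{2T-T_2}$. For the first $d-r$ components this is their definition. For the others it follows from $\|\nabla X^{T_1}\|_0\le C\Lambda^{2T_1}$, which is a consequence of step 3. Thus (\ref{tame}) gives:
$$\|\mathcal D_T\|_0\le C\Lambda^{4\epsilon T-2T_2},\qquad\|\nabla^2v\|_0\le C\Lambda^{2\epsilon T+2T_1}.$$
Recall that $T_1/T_2=\frac{d-k}{k+r}<\gamma$. If $\epsilon$ is small in terms of $d,k,\gamma$, the theorem follows with $\sigma=\Lambda^{2T_2-5\epsilon T}$ and $\Lambda$ large. \qed

\section{The Nash-Kuiper scheme: proofs of Theorems \ref{thVK} and \ref{thII}}\label{s5}

{\bf 1. (Parameters)} Choose $\gamma$ with $\alpha<\frac1{1+2\gamma}<\min\{\frac\beta2,\alpha_0\}$. Then $\gamma>\frac{d-k}{k+r}$. The tameness constants arising below depend only on $d,k$ and, for (\ref{II}), on $g$. We fix, in this order, a large $\sigma$ from Theorem \ref{thstage} with its matrix $H$, a small $\delta_0$, the initial subsolution, and a large $\M_0$. Put:
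$$H_*=\frac H{1-2/\sigma},\qquad\delta_n=\Big(\frac2\sigma\Big)^n\delta_0,\qquad\M_n=(3\sigma^\gamma)^n\M_0,\qquad l_n=\frac{\delta_n^{1/2}}{\M_n}.$$
For large $\sigma$, the sequences $l_n^\beta/\delta_n$ and $\delta_n^{1/2}l_n^{-\alpha}$ decrease geometrically.

The $n$-th iterate is defined on the neighbourhood $\omega_n$ of $\bar\omega$ of radius $4\sum_{m\ge n}l_m$. In the $n$-th step we write $\delta,\M,l$ for $\delta_n,\M_n,l_n$, and a bar denotes isotropic mollification at scale $l$ with an even kernel.

\medskip

{\bf 2. (Iteration for (\ref{II}))} For small $\delta_0$, the map $u$ is a strictly short immersion for $g-2\delta_0H_*$ on a slightly larger contractible domain. By the Nash-Kuiper theorem \cite{Na,Ku} and smoothing, there is a smooth immersion $u_0$, arbitrarily close to $u$ in $\C^0$, whose metric is arbitrarily close to $g-2\delta_0H_*$. Let $E^0$ be a smooth orthonormal normal frame of $u_0$, and take $\M_0\ge\|\nabla^2u_0\|_0+\|\nabla E^0\|_0$.

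We construct $u_n$ satisfying, on $\omega_n$ and $\omega_{n+1}$ respectively:
\begin{gather}
\big\|\tfrac12(g-du_n^2)-\delta_nH_*\big\|_0\le\delta_n,\qquad\|\nabla^2u_n\|_0\le\M_n,\label{it1}\\
\|\nabla^j(u_{n+1}-u_n)\|_0\le C_\sigma\delta_n^{1/2}l_n^{1-j}\qquad\text{for }j=0,1,2.\label{it2}
\end{gather}

Given $u_n$, let $\mathsf T=\nabla\bar u_n(d\bar u_n^2)^{-1}$. Let $E$ be obtained by projecting $\bar E^0$ onto the normal space of $\bar u_n$ and orthonormalizing. By (\ref{it2}), the pair $(\nabla\bar u_n,\bar E^0)$ is within $C_\sigma\delta_0^{1/2}$ of $(\nabla u_0,E^0)$. So $E$ and $\mathsf T$ are smooth functions of this pair, on a compact set determined by $g$, and:
$$\|\nabla^jE\|_0+\|\nabla^j\mathsf T\|_0\le C_j\delta^{1/2}l^{-j}\qquad\text{for }j\ge1.$$
Define:
$$D(x)=\frac1{2\delta}(\bar g-d\bar u_n^2)(lx)-H_*,\qquad b(x)=\frac1\M(E^T\nabla^2\bar u_n)(lx).$$
Cut these fields off at unit distance from $\omega_{n+1}/l$. By (\ref{it1}) and (\ref{comm}), they form a tame pair. With $V,W$ given by Theorem \ref{thstage}, set:
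$$u_{n+1}=\bar u_n+l\delta^{1/2}E\,V(\cdot/l)+l\delta\,\mathsf T\,W(\cdot/l).$$
Then (\ref{it2}) holds, and for small $\delta_0$:
$$\|\nabla^2u_{n+1}\|_0\le\M(1+\sigma^\gamma+C_\sigma\delta^{1/2})\le\M_{n+1}.$$
Using $E^T\nabla\bar u_n=0$, $E^TE=\Id_k$ and $\mathsf T^T\nabla\bar u_n=\Id_d$, we get:
$$\tfrac12du_{n+1}^2=\tfrac12d\bar u_n^2+\delta\,\mathcal Q_b(V,W)(\cdot/l)+O(C_\sigma\delta^{3/2}).$$
Since $\delta(H_*-H)=\delta_{n+1}H_*$, it follows that:
$$\big\|\tfrac12(g-du_{n+1}^2)-\delta_{n+1}H_*\big\|_0\le\frac\delta\sigma+C_\sigma\delta^{3/2}+C\|g\|_{\C^\beta}l^\beta\le\delta_{n+1},$$
provided $\delta_0$ is small and $\M_0$ is large. This is (\ref{it1}) at $n+1$.

\medskip

{\bf 3. (Convergence)} Cut off the differences in (\ref{it2}) outside $\bar\omega$ at scale $l_{n+1}$. By interpolation, their $\C^{1,\alpha}$ norms are at most $C_\sigma\delta_n^{1/2}l_n^{-\alpha}$, which is summable. By (\ref{it1}), the limit solves (\ref{II}). It differs from $u_0$ by at most $C_\sigma/\M_0$ in $\C^0$. This proves Theorem \ref{thII}.

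\medskip

{\bf 4. (Iteration for (\ref{VK}))} By \cite[Theorem 1.1]{L}, a strict subsolution of (\ref{VK}) with H\"older data is a uniform limit of $\C^1$ solutions. Apply this to $A-\delta_0H_*$ on a slightly larger domain, and mollify. This gives smooth $(v_0,w_0)$, arbitrarily close to $(v,w)$ in $\C^0$, for which the following holds at $n=0$:
$$\big\|A-\tfrac12dv_n^2-\sym\nabla w_n-\delta_nH_*\big\|_0\le\delta_n,\qquad\|\nabla^2v_n\|_0\le\M_n .$$
We also take $\M_0\ge\|\nabla^2w_0\|_0$. Apply Theorem \ref{thstage}, after the same cut-off, to:
$$D(x)=\frac1\delta\big(\bar A-\tfrac12d\bar v_n^2-\sym\nabla\bar w_n\big)(lx)-H_*,\qquad b(x)=\frac1\M\nabla^2\bar v_n(lx),$$
and set:
\begin{align*}
v_{n+1}&=\bar v_n+l\delta^{1/2}V(\cdot/l),\\
w_{n+1}&=\bar w_n-l\delta^{1/2}(\nabla\bar v_n)^TV(\cdot/l)+l\delta\,W(\cdot/l).
\end{align*}
This adds exactly $\delta\mathcal Q_b(V,W)(\cdot/l)$ to $\frac12d\bar v_n^2+\sym\nabla\bar w_n$. The induction therefore closes as in step 2, and $v_n$ obeys (\ref{it2}).

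In particular, $\|\nabla v_n\|_0$ is bounded independently of $n$ and $\M_0$. Hence $\|\nabla^2w_{n+1}\|_0\le\|\nabla^2w_n\|_0+C'\M_n$, with $C'$ independent of $n$ and $\M_0$. Summing, we get $\|\nabla^2w_n\|_0\le C'\M_n$ after enlarging $C'$. So $w_n$ also obeys (\ref{it2}), with a constant independent of $n$ and $\M_0$. The argument of step 3 now proves Theorem \ref{thVK}. \qed

\end{document}
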